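\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\TV}{TV}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Almost quadratic bounds in the Bogolyubov-Ruzsa lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite subset $A$ of an Abelian group with $|A+A| \leq K|A|$ has a coset progression of dimension $\log^{2+o(1)}2K$ and size $\exp(-\log^{2+o(1)}2K)|A|$ inside $2A-2A$. With a slowly growing number of summands the exponent falls to $1+o(1)$. In groups of bounded exponent $O_\epsilon(1)$ summands give the exponent $1+\epsilon$, and $(\log\log K)^{O(1)}$ summands give polynomial bounds.
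\end{abstract}

\maketitle

\section{Introduction}

Polcyn, Reiher and Schoen \cite{PRS} have recently brought a new tool to Bogolyubov's lemma, namely an inequality for the entropies of sums of random characters. They apply it once, in groups of bounded exponent. We shall give an inequality of this kind which can be iterated and which needs no torsion, and use it to prove the following theorem. Throughout the paper we write
\begin{equation*}
L:=\log 2K \quad\textrm{and}\quad \omega(t):=\exp((\log\log 16t)^2),
\end{equation*}
so that $\omega(t)=t^{o(1)}$ as $t \rightarrow \infty$.

\begin{theorem}\label{thm.main}
Let $A$ and $S$ be finite non-empty subsets of an Abelian group $G$ with $|A+S| \leq K\min\{|A|,|S|\}$. Then there is a proper symmetric coset progression $M \subset (A-A)+(S-S)$ with
\begin{equation*}
\dim M \leq L^2\omega(L)^{O(1)} \quad\textrm{and}\quad |M| \geq \exp(-L^2\omega(L)^{O(1)})|A+S|.
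\end{equation*}
If $G$ is finite and $A$ and $S$ have density at least $1/K$, then $(A-A)+(S-S)$ also contains a Bohr set whose rank and reciprocal radius are at most $L^2\omega(L)^{O(1)}$.
\end{theorem}

Results of this shape go back to Bogolyubov \cite{Bog} for dense sets, to Ruzsa \cite{Ruz} for sets of integers with small doubling, and to Green and Ruzsa \cite{GR} in general. After a breakthrough by Schoen \cite{Sch}, Sanders \cite{San12} used the almost-periodicity method of Croot and Sisask \cite{CS} to prove Theorem \ref{thm.main} with $L^{6+o(1)}$ in place of our $L^{2+o(1)}$, and with $L^{4+o(1)}$ when $G$ is torsion-free or has bounded exponent. For dense sets the exponent has very recently been lowered from $4$ to $3$ by Fei \cite{Fei} and, independently, by Hosseini, Kelley and Lovett \cite{HKL}. As far as we know, $3$ was the best exponent for $2A-2A$ even in $\F_2^n$. With more summands, and in groups of bounded exponent, the record was $2$: in $\F_2^n$ it is attained for $4A-4A$ in \cite{HKL} and for $6A-6A$ in \cite{PRS}.

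We deduce Theorem \ref{thm.main} from a result which has more summands and an almost optimal bound.

\begin{theorem}\label{thm.many}
Let $A$ be a finite non-empty subset of an Abelian group $G$ with $|A+A| \leq K|A|$. Then for some $m \leq \omega(L)^{O(1)}$ there is a proper symmetric coset progression $M \subset mA-mA$ with
\begin{equation*}
\dim M \leq L\omega(L)^{O(1)} \quad\textrm{and}\quad |M| \geq \exp(-L\omega(L)^{O(1)})|A|.
\end{equation*}
If $G$ is finite and $A$ has density at least $1/K$, then $mA-mA$ also contains a Bohr set whose rank and reciprocal radius are $O(L\log^216L)$.
\end{theorem}

Bounded torsion lets us do better on both counts.

\begin{theorem}\label{thm.exp}
Let $G$ be an Abelian group of exponent $r\geq 2$, and let $A,S \subset G$ be finite and non-empty.
\begin{enumerate}
\item If $|A+A| \leq K|A|$, $\ell \in \N$ and $m:=2(r+1)^\ell$, then $mA-mA$ contains a subgroup of size at least
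\begin{equation*}
\exp\big(-O_r\big(L^{1+1/(2^\ell-1)}\big)\big)|A|,
\end{equation*}
where the implied constant does not depend on $\ell$. In particular, for some $m=O_r((\log 16L)^{\log_2(r+1)})$ the set $mA-mA$ contains a subgroup of size at least $(2K)^{-O_r(1)}|A|$.
\item If $|A+S| \leq K\min\{|A|,|S|\}$, then $(A-A)+(S-S)$ contains a subgroup of size at least $\exp(-O_r(L^2(\log 16L)^{2\log_2(r+1)}))|A+S|$.
\end{enumerate}
\end{theorem}

For dense sets the case $\ell=1$ of the first part is the theorem of \cite{PRS}, and every larger $\ell$ gives an exponent below $2$. A subgroup of size $(2K)^{-O_r(1)}|A|$ was previously available from the resolution of Marton's conjecture by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}, but with $L^{O_r(1)}$ summands rather than $(\log L)^{O_r(1)}$.

What one would really like is the polynomial Bogolyubov conjecture, which asks for bounds linear in $L$ with an absolutely bounded number of summands. We do not prove this. However, an example in \cite{HKL} shows that the almost-periodicity statement behind Theorem \ref{thm.main} has the best possible exponent. We return to these matters in \S\ref{sec.end}. The next section fixes notation, and the one after it describes the proof informally.

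\section{Notation}

Logarithms are natural unless a base is shown, and implied constants are absolute unless they carry a subscript. For a set $E$ we write $jE$ for the $j$-fold sumset, while $c\cdot Y$ denotes the dilate of a random variable $Y$ by an integer $c$. We shall use the Pl\"unnecke-Ruzsa inequalities \cite[Chapter 6]{TV}: if $|A+S| \leq K|A|$ then $|jS-j'S| \leq K^{j+j'}|A|$. We put $\rho_x(f)(y):=f(y+x)$, write $\mu_S$ for the uniform probability measure on $S$, and take $\ell^p$-norms with respect to counting measure.

A \emph{coset progression} of dimension $d$ is a set
\begin{equation*}
x_0+H+\{l_1x_1+\dots+l_dx_d: a_i \leq l_i \leq b_i \textrm{ for all } i\},
\end{equation*}
where $H$ is a finite subgroup and the $a_i$, $l_i$ and $b_i$ are integers. It is \emph{proper} if its size is $|H|\prod_i(b_i-a_i+1)$, and \emph{symmetric} if $x_0=0$ and $a_i=-b_i$ for all $i$.

When $G$ is finite we write its dual group $\wh{G}$ additively, so that $(\gamma+\gamma')(x)=\gamma(x)\gamma'(x)$. For $\Lambda \subset \wh{G}$ the set
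\begin{equation*}
\Bohr(\Lambda,\delta):=\{x \in G: |1-\gamma(x)| \leq \delta \textrm{ for all }\gamma \in \Lambda\}
\end{equation*}
is a \emph{Bohr set} of rank $|\Lambda|$ and radius $\delta$.

Our random variables will mostly take values in $\wh{G}$. Such a variable $Y$ is \emph{symmetric} if $-Y$ has the same law as $Y$. Its characteristic function is $\varphi_Y(x):=\E\, Y(x)$ for $x \in G$, and we call $Y$ \emph{band-limited to $E$} if $\varphi_Y$ vanishes outside $E \subset G$. In that case Fourier inversion gives
\begin{equation}\label{eqn.inv}
\P(Y=\gamma)=\frac{1}{|G|}\sum_{x \in E}\varphi_Y(x)\overline{\gamma(x)} \leq \frac{|E|}{|G|} \textrm{ for all } \gamma \in \wh{G}.
\end{equation}

We write $\HH$ for Shannon entropy and $\II$ for mutual information. For independent $B$ and $Y$ we put
\begin{equation*}
\Delta(B;Y):=\HH(B+Y)-\HH(B)=\II(Y;B+Y).
\end{equation*}
This depends only on the two laws, and is always to be evaluated on independent copies. It measures how far $B$ is from being invariant under translation by $Y$, and has the following standard properties.

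\begin{lemma}\label{lem.basic}
Let $B,B',Y,Y'$ be independent. Then
\begin{enumerate}
\item $0 \leq \Delta(B+B';Y) \leq \Delta(B;Y)$;
\item $\Delta(B;Y+Y')=\Delta(B;Y)+\Delta(B+Y;Y') \leq \Delta(B;Y)+\Delta(B;Y')$;
\item $\Delta(c\cdot B;c\cdot Y) \leq \Delta(B;Y)$ for $c \in \Z$, and $\Delta(B;-Y)=\Delta(B;Y)$ if $B$ is symmetric;
\item $\Delta(B+B';2\cdot Y) \leq 2\Delta(B;Y)$ if $B'$ has the same law as $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (3) follow from the data processing inequality, and (2) follows from the definition and (1). For (4), data processing bounds the left hand side by
\begin{equation*}
\II(Y;(B+Y,B'+Y))=\HH(B+Y,B'+Y)-2\HH(B) \leq 2\Delta(B;Y).\qedhere
\end{equation*}
\end{proof}

\section{A sketch of the argument}

The Croot-Sisask lemma supplies, for any $k$, a set $X$ of size $\exp(-O(k^2L^2))|A|$ with $kX \subset 2A-2A$. In \cite{San12} one takes $k$ of order $L$ and then finds structure in $kX$ by Fourier analysis, which accounts for the fourth power of $L$. Theorem \ref{thm.many}, applied to $X$, does the same job with $k=L^{o(1)}$. Thus nearly all our work goes into Theorem \ref{thm.many}.

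\subsection*{The model case: dense sets in characteristic two}
Let $A \subset \F_2^n$ have density $1/K$. Suppose that a random character $Y$ is band-limited to $E$, and lies in one coset of a subspace $W$ with probability $3/4$. Then $\varphi_Y$ has no zeros on $W^\perp$, so $W^\perp \subset E$. We therefore want a $Y$ which is band-limited to a short sumset of $A$ and is concentrated on a coset of small dimension. For the latter it is enough to find some $B$ of small entropy for which $\Delta(B;Y)$ is a small constant.

It is not hard to begin with $B=0$ and a variable $Y$, band-limited to $2A-2A$, for which $\Delta(B;Y)=\HH(Y)=O(L)$. Adding copies of $Y$ to $B$ can only decrease $\Delta(B;Y)$, though it need not make it small: think of $Y$ uniform on a huge independent set. What it does do, by the pigeonhole principle, is make the \emph{rate} of decrease small.

Now take three independent copies $Y_1,Y_2,Y_3$ of $Y$ and let $Y^*$ be $Y_1$ conditioned on their differences. This triples the number of summands in the band. In return, for a suitable value of the differences, we have
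\begin{equation}\label{eqn.model}
\Delta(B;Y^*) \leq 3\big(\Delta(B;Y)-\Delta(B+Y_2+Y_3;Y)\big),
\end{equation}
and so a small rate of decrease for $Y$ becomes a small value for $Y^*$. Altogether we can replace $\Delta$ by $O(\Delta/k)$ while adding $O(k\Delta)$ to the entropy of $B$.

The cost is proportional to the current value of $\Delta$, so as $\Delta$ falls we can afford larger and larger $k$. The decay is then doubly exponential, and about $\log\log L$ steps are enough.

\subsection*{The general case: doing without torsion}
Inequality (\ref{eqn.model}) fails in general. If $Y$ and $B$ are discrete Gaussians and $B$ is much the wider, then the left hand side is of first order in the ratio of the variances and the right hand side is of second order.

The proof of (\ref{eqn.model}) looks at $B+Y_1+Y_2+Y_3$, and uses the fact that the index set can be covered evenly by sets whose coefficients sum to zero in $\F_2$. Over $\Z$ we cannot do this when the coefficients total $1$. But with $O(n)$ copies of $Y$, and coefficients $\pm 2^a$ for $0 \leq a \leq n$, we can leave a total weight of just $2^{-n}$ uncovered. The price is that we must follow $\Delta(B;2^a\cdot Y)$ for a range of $a$, and that the number of copies grows from step to step. This is where the function $\omega$ comes from.

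The starting variable is constructed in \S\ref{sec.band}. The general form of (\ref{eqn.model}) is proved in \S\ref{sec.ineq} and iterated in \S\ref{sec.iter}. In \S\ref{sec.bohr} we pass from an almost invariant variable to a Bohr set, and in \S\ref{sec.pf} we prove Theorems \ref{thm.main} and \ref{thm.many}. Theorem \ref{thm.exp} is proved in the appendix, which does not use \S\ref{sec.iter}.

\section{Band-limited random variables}\label{sec.band}

In \S\S\ref{sec.band}--\ref{sec.bohr} the group $G$ is finite. The aim of this section is to transfer small doubling from $G$ to $\wh{G}$.

\begin{proposition}\label{prop.start}
Let $A \subset G$ be non-empty with $|A+A| \leq K|A|$, and put $N:=|G|/|A|$. Then there is a symmetric $\wh{G}$-valued random variable $Z$, band-limited to $2A-2A$, with
\begin{equation*}
\HH(Z) \leq \log N+14\log K \quad\textrm{and}\quad \Delta(Z;Z) \leq 36\log K.
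\end{equation*}
\end{proposition}

We first introduce the operation on which the paper is based. Let $Y_1,\dots,Y_j$ be independent copies of $Y$ and put
\begin{equation}\label{eqn.D}
D:=(Y_2-Y_1,\dots,Y_j-Y_1).
\end{equation}
For any $u$ with $\P(D=u)>0$ we write $Y^{(u)}$ for $Y_1$ conditioned on $D=u$, and call it a \emph{$j$-fold sifting} of $Y$. If $Y$ is uniform on a set then $Y^{(u)}$ is uniform on an intersection of $j$ translates of that set. This is a familiar device in physical space, for example in \cite{Sch,CS} and in the work of Kelley and Meka \cite{KM}, from which we take the name. Here it is used in frequency space, where it has the following effect.

\begin{lemma}\label{lem.sift}
If $Y$ is band-limited to $E$, then every $j$-fold sifting of $Y$ is band-limited to $jE$.
\end{lemma}
\begin{proof}
The mass function of $Y^{(u)}$ is proportional to a product of $j$ translates of the mass function of $Y$. By (\ref{eqn.inv}) each translate is a linear combination of the functions $\gamma \mapsto \overline{\gamma(x)}$ with $x \in E$. The product is therefore a linear combination of these functions with $x \in jE$, and the claim follows by orthogonality.
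\end{proof}

The middle step in the next proof is the entropic Balog-Szemer\'edi-Gowers argument; compare \cite{Tao,GGMT1}.

\begin{proof}[Proof of Proposition \ref{prop.start}]
Put
\begin{equation*}
\sigma(\gamma):=\frac{1}{|G||A|}\Big|\sum_{a \in A}\gamma(a)\Big|^2 \quad\textrm{and}\quad g(x):=\frac{|A \cap (A+x)|}{|A|}.
\end{equation*}
Then $\sigma$ is a symmetric probability mass function on $\wh{G}$, bounded by $1/N$, and its characteristic function is $g$, which is supported on $A-A$. We have $\sum_xg(x)=|A|$, and Cauchy-Schwarz gives $\sum_xg(x)^2 \geq |A|^2/|A+A| \geq |A|/K$. By Cauchy-Schwarz once more,
\begin{equation*}
\Theta:=\sum_{\gamma_1,\gamma_2}\sigma(\gamma_1)\sigma(\gamma_2)\sigma(\gamma_1+\gamma_2)=\frac{1}{|G|}\sum_xg(x)^3 \geq \frac{1}{K^2N}.
\end{equation*}

Let $(\Gamma_1,\Gamma_2)$ have mass function $\Theta^{-1}\sigma(\gamma_1)\sigma(\gamma_2)\sigma(\gamma_1+\gamma_2)$. This is at most $K^2/N^2$, so
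\begin{equation*}
\HH(\Gamma_1,\Gamma_2) \geq 2\log N-2\log K.
\end{equation*}
Each of $\Gamma_1$, $\Gamma_2$ and $\Gamma_1+\Gamma_2$ has mass function $\Theta^{-1}\sigma\cdot(\sigma\ast\sigma)$. By the inequalities of Gibbs and Jensen their common entropy is at most
\begin{equation*}
\E\log\frac{1}{\sigma(\Gamma_1)} \leq \log \E\frac{1}{\sigma(\Gamma_1)} \leq \log\frac{1}{\Theta} \leq \log N+2\log K.
\end{equation*}

Let $(\Gamma_1',\Gamma_2')$ be a copy of $(\Gamma_1,\Gamma_2)$ with the same sum, conditionally independent given that sum. The variable $U:=\Gamma_1-\Gamma_1'=\Gamma_2'-\Gamma_2$ is determined by each of the pairs $(\Gamma_1,\Gamma_1')$ and $(\Gamma_2,\Gamma_2')$. Submodularity of entropy therefore gives
\begin{align*}
\HH(U) &\leq \HH(\Gamma_1,\Gamma_1')+\HH(\Gamma_2,\Gamma_2')-\HH(\Gamma_1,\Gamma_2,\Gamma_1',\Gamma_2')\\
&\leq 2\HH(\Gamma_1)+2\HH(\Gamma_2)+\HH(\Gamma_1+\Gamma_2)-2\HH(\Gamma_1,\Gamma_2) \leq \log N+14\log K.
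\end{align*}
The same bound holds for $\HH(U\mid \Gamma_1+\Gamma_2)$. Hence there is a $z$ such that, if $X$ and $X'$ are independent copies of $\Gamma_1$ conditioned on $\Gamma_1+\Gamma_2=z$, then $Z:=X-X'$ has entropy at most $\log N+14\log K$.

The mass function of $X$ is proportional to $\sigma(\gamma)\sigma(\gamma-z)$, so $X$ is band-limited to $2A-2A$ by Lemma \ref{lem.sift}. So is $Z$, because $\varphi_Z=|\varphi_X|^2$. Since $|2A-2A| \leq K^4|A|$, (\ref{eqn.inv}) gives $\HH(X) \geq \log N-4\log K$. Finally, by parts (1) and (2) of Lemma \ref{lem.basic},
\begin{equation*}
\Delta(Z;Z) \leq \Delta(-X;X)+\Delta(X;-X)=2(\HH(Z)-\HH(X)) \leq 36\log K.\qedhere
\end{equation*}
\end{proof}

\section{An entropy inequality for siftings}\label{sec.ineq}

Let $c_1,\dots,c_j$ be integers. We call $F \subset \{1,\dots,j\}$ \emph{balanced} if multiplication by $\sum_{i \in F}c_i$ annihilates $\wh{G}$. A \emph{packing} is an assignment of weights $\lambda_F \geq 0$ to the balanced sets such that the \emph{load}
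\begin{equation*}
w_i:=\sum_{F \ni i}\lambda_F
\end{equation*}
is at most $1$ for every $i$. The following is the main ingredient of the paper.

\begin{proposition}\label{prop.key}
Let $B,Y_1,\dots,Y_j$ be independent, with each $Y_i$ a copy of $Y$, and let $D$ be as in (\ref{eqn.D}). Let $c_1,\dots,c_j$ be integers with sum $s$, and fix a packing. Then
\begin{equation*}
\sum_u\P(D=u)\Delta(B;s\cdot Y^{(u)}) \leq \sum_{i=1}^j\Big(\Delta(B;c_i\cdot Y)-w_i\Delta\Big(B+\sum_{i' \neq i}c_{i'}\cdot Y_{i'};c_i\cdot Y\Big)\Big).
\end{equation*}
\end{proposition}

This was inspired by \cite[Proposition 4.1]{PRS}, where, in a group of exponent $r$, a Hellinger-type defect is bounded by a second difference of entropies involving $r+1$ copies of a variable. That corresponds to taking all the $c_i$ equal to $1$. For us it matters that both sides of the inequality are built from the same functional $\Delta$, so that it can be iterated, and that the coefficients are free.

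The proof combines the trick of taking a conditionally independent copy (see \cite{ZY}) with a well-known form of Shearer's inequality (see \cite{MT}), which we record first.

\begin{lemma}\label{lem.shearer}
Let $V_1,\dots,V_j$ be independent, let $W$ be any random variable, and let $\lambda_F \geq 0$ satisfy $\sum_{F \ni i}\lambda_F \leq 1$ for all $i$. Then
\begin{equation*}
\sum_F\lambda_F\II((V_i)_{i \in F};W) \leq \II((V_1,\dots,V_j);W).
\end{equation*}
\end{lemma}
\begin{proof}
Put $a_i:=\HH(V_i)-\HH(V_i\mid W,V_1,\dots,V_{i-1}) \geq 0$. By independence and the chain rule the right hand side is $\sum_ia_i$. In the same way, and because conditioning reduces entropy, $\II((V_i)_{i \in F};W) \leq \sum_{i \in F}a_i$. Multiply by $\lambda_F$ and sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.key}]
Put $W:=B+\sum_ic_i\cdot Y_i$. This differs from $B+s\cdot Y_1$ by a function of $D$, so the left hand side of the proposition is
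\begin{equation}\label{eqn.lhs}
\HH(W\mid D)-\HH(B)=\big(\HH(W)-\HH(B)\big)-\II(D;W).
\end{equation}
By Lemma \ref{lem.basic}(2) the term in brackets is at most $\sum_i\Delta(B;c_i\cdot Y)$. It remains to bound $\II(D;W)$ from below.

Let $V=(V_1,\dots,V_j)$ be sampled from the conditional law of $(Y_1,\dots,Y_j)$ given $D$, conditionally independently of $(B,Y_1,\dots,Y_j)$. Then $V$ has the same law as $(Y_1,\dots,Y_j)$, so its coordinates are independent. Moreover $V$ determines $D$, and is independent of $W$ given $D$, whence $\II(V;W)=\II(D;W)$.

The difference $V_i-Y_i$ is the same for all $i$. So if $F$ is balanced then
\begin{equation*}
U_F:=\sum_{i \in F}c_i\cdot Y_i=\sum_{i \in F}c_i\cdot V_i,
\end{equation*}
and $U_F$ is a function of $(V_i)_{i \in F}$. Lemma \ref{lem.shearer} now gives
\begin{equation*}
\II(D;W) \geq \sum_F\lambda_F\II(U_F;W).
\end{equation*}
As $U_F$ is independent of $W-U_F$, we have $\II(U_F;W)=\Delta(W-U_F;U_F)$. Adding the terms of $U_F$ one at a time and using Lemma \ref{lem.basic}(1), we get
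\begin{equation*}
\II(U_F;W) \geq \sum_{i \in F}\Delta\Big(B+\sum_{i' \neq i}c_{i'}\cdot Y_{i'};c_i\cdot Y\Big).
\end{equation*}
Inserting the last two estimates in (\ref{eqn.lhs}) completes the proof.
\end{proof}

\section{Repeated sifting}\label{sec.iter}

We now iterate Proposition \ref{prop.key} to obtain the following.

\begin{proposition}\label{prop.iter}
Let $A \subset G$ be non-empty with $|A+A| \leq K|A|$, put $N:=|G|/|A|$, and let $\ell \in \N$ and $m:=2^{5\ell^2}$. Then there are $\wh{G}$-valued random variables $B$ and $Y$ such that $Y$ is band-limited to $mA-mA$ and
\begin{equation*}
\max_\gamma\P(B=\gamma) \leq \frac{K^4}{N},\quad \HH(B) \leq \log N+O(4^\ell L),\quad \Delta(B;Y)=O(2^{\ell-2^\ell}L).
\end{equation*}
\end{proposition}

We need coefficients with an almost perfect packing in every group. The construction passes the imbalance up through the powers of two, halving it each time, much as in Hyers' proof \cite{Hye} of the stability of the additive functional equation. Weights of different sizes are also used, for $\F_p^n$, in \cite[\S4]{HKL}.

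\begin{lemma}\label{lem.coeff}
Let $n \in \N$ and $j:=4n+3$. Let the list $c_1,\dots,c_j$ consist of two copies of $2^a$ for each $0 \leq a \leq n$, two copies of $-2^a$ for each $1 \leq a \leq n$, and one copy of $-1$. Then $\sum_ic_i=1$, and there is a packing, supported on sets $F$ with $\sum_{i \in F}c_i=0$, for which
\begin{equation*}
w_i=1-2^{-n-1} \textrm{ if } c_i=2^n, \quad\textrm{and}\quad w_i=1 \textrm{ otherwise}.
\end{equation*}
\end{lemma}
\begin{proof}
For each $0 \leq a \leq n$ share a total weight of $2-2^{-a}$ equally among the pairs of indices with coefficients $2^a$ and $-2^a$. This puts a load of $1$ on the index with coefficient $-1$, and a load of $1-2^{-a-1}$ on every other index with coefficient $\pm2^a$.

For each $0 \leq a<n$ there are two triples of indices with coefficients $2^a,2^a,-2^{a+1}$. Give each of them weight $2^{-a-2}$. This adds $2^{-a-1}$ to the load on each index with coefficient $2^a$, and $2^{-a-2}$ to the load on each index with coefficient $-2^{a+1}$. The totals are as claimed.
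\end{proof}

To follow several dilates at once we write
\begin{equation*}
\cE_J(B;Y):=\sum_{a=0}^J\Delta(B;2^a\cdot Y).
\end{equation*}
The next lemma is a single step of the iteration.

\begin{lemma}\label{lem.step}
Let $B$ be symmetric, and let $k,n,J \in \N$ with $n \leq J$. Then for any $Y$ there is a $(4n+3)$-fold sifting $Y^*$ of $Y$, and a sum $B^*$ of $B$ and an independent symmetric variable, such that
\begin{equation*}
\HH(B^*) \leq \HH(B)+4k\cE_J(B;Y)
\end{equation*}
and
\begin{equation*}
\cE_{J-n}(B^*;Y^*) \leq \Big(\frac{4(n+1)}{k}+2^{-n}\Big)\cE_J(B;Y).
\end{equation*}
\end{lemma}
\begin{proof}
Write $\cE:=\cE_J(B;Y)$. Using independent copies of $Y$, form the symmetric variable
\begin{equation*}
\Xi:=\sum_{a=0}^J2^a\cdot(Y_{a,1}+Y_{a,2}-Y_{a,3}-Y_{a,4}),
\end{equation*}
and let $B_t$ be the sum of $B$ and $t$ independent copies of $\Xi$. Each $B_t$ is symmetric, so we may put
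\begin{equation*}
e_t(a):=\Delta(B_t;2^a\cdot Y)=\Delta(B_t;-2^a\cdot Y).
\end{equation*}
These numbers are non-negative and non-increasing in $t$, and $\sum_ae_0(a)=\cE$. Hence there is some $0 \leq t<k$ with
\begin{equation}\label{eqn.pigeon}
\sum_{a=0}^J(e_t(a)-e_{t+1}(a)) \leq \cE/k.
\end{equation}
Put $B^*:=B_t$. By Lemma \ref{lem.basic}(2) we have $\HH(B^*)-\HH(B) \leq 4t\cE$, which is the first claim.

Take the coefficients and packing of Lemma \ref{lem.coeff}, and write $|c_i|=2^{a_i}$. For $0 \leq b \leq J-n$ apply Proposition \ref{prop.key} to $B^*$ and the coefficients $2^bc_i$, which have sum $2^b$ and admit the same packing. Every subsum of $\sum_i2^bc_i\cdot Y_i$ has the law of a subsum of $\Xi$. So, by Lemma \ref{lem.basic}(1), the quantity multiplying $w_i$ in the proposition is at least $e_{t+1}(b+a_i)$. It follows that
\begin{align*}
\sum_u\P(D=u)\Delta(B^*;2^b\cdot Y^{(u)}) &\leq \sum_{i}\big(e_t(b+a_i)-w_ie_{t+1}(b+a_i)\big)\\
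&\leq 4\sum_{a=0}^n\big(e_t(b+a)-e_{t+1}(b+a)\big)+2^{-n}e_{t+1}(b+n).
\end{align*}
Now sum over $b$. Each value of $b+a$ occurs at most $n+1$ times, so (\ref{eqn.pigeon}) gives
\begin{equation*}
\sum_u\P(D=u)\cE_{J-n}(B^*;Y^{(u)}) \leq 4(n+1)\cE/k+2^{-n}\cE.
\end{equation*}
We take $Y^*:=Y^{(u)}$ for a value $u$ which does at least as well as the average.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.iter}]
For $0 \leq \nu<\ell$ put
\begin{equation*}
n_\nu:=2^\nu+1 \quad\textrm{and}\quad k_\nu:=8(n_\nu+1)2^{2^\nu},
\end{equation*}
and for $0 \leq \nu \leq \ell$ put $J_\nu:=n_\nu+\dots+n_{\ell-1}$. Thus $J_\ell=0$ and $J_0=O(2^\ell)$. Let $Z$ be the variable from Proposition \ref{prop.start}. With independent copies $Z_a,Z_a'$ of $Z$, we begin from
\begin{equation*}
Y_0:=Z \quad\textrm{and}\quad B_0:=\sum_{a=0}^{J_0}2^a\cdot(Z_a+Z_a').
\end{equation*}
For $a \geq 1$, parts (3) and (4) of Lemma \ref{lem.basic} give
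\begin{equation*}
\Delta(2^{a-1}\cdot(Z_{a-1}+Z_{a-1}');2^a\cdot Z) \leq 2\Delta(Z;Z).
\end{equation*}
Building up $B_0$ one term at a time, in increasing order of $a$, we conclude that
\begin{equation*}
\HH(B_0) \leq \HH(Z)+(4J_0+1)\Delta(Z;Z) \leq \log N+O(2^\ell L).
\end{equation*}
Also $\Delta(B_0;2^a\cdot Z) \leq \Delta(2^a\cdot Z;2^a\cdot Z) \leq \Delta(Z;Z)$ for $a \leq J_0$, so that
\begin{equation*}
\cE:=\cE_{J_0}(B_0;Y_0)=O(2^\ell L).
\end{equation*}

Obtain $(B_{\nu+1},Y_{\nu+1})$ from $(B_\nu,Y_\nu)$ by Lemma \ref{lem.step} with parameters $k_\nu$, $n_\nu$ and $J_\nu$. Since $4(n_\nu+1)/k_\nu+2^{-n_\nu}=2^{-2^\nu}$, induction shows that
\begin{equation*}
\cE_{J_\nu}(B_\nu;Y_\nu) \leq 2^{1-2^\nu}\cE,
\end{equation*}
and hence that $\HH(B_{\nu+1})-\HH(B_\nu) \leq 64(n_\nu+1)\cE$. The required entropy bounds for $B:=B_\ell$ and $Y:=Y_\ell$ follow.

The variable $B$ is the sum of $Z$ and something independent of $Z$, so by (\ref{eqn.inv}) its mass function is at most $|2A-2A|/|G| \leq K^4/N$. Lastly, Lemma \ref{lem.sift} shows that $Y$ is band-limited to $m'(A-A)$, where
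\begin{equation*}
m'=2\prod_{\nu<\ell}(4n_\nu+3) \leq 2\prod_{\nu<\ell}2^{\nu+4} \leq m.\qedhere
\end{equation*}
\end{proof}

\section{From invariance to Bohr sets}\label{sec.bohr}

Fix a $\wh{G}$-valued random variable $B$. Writing $\TV$ for total variation distance, put
\begin{equation*}
\Lambda_\eta:=\{\gamma \in \wh{G}: \TV(B,B+\gamma) \leq \eta\}.
\end{equation*}
These sets are symmetric and contain $0$, and $\Lambda_\eta+\Lambda_{\eta'} \subset \Lambda_{\eta+\eta'}$ by the triangle inequality. They will be our frequency sets. The first lemma shows that their Bohr sets lie where we want them.

\begin{lemma}\label{lem.conc}
Let $\eta>0$, and let $Y$ be band-limited to $E$ with $\Delta(B;Y) \leq \eta^2/32$. Then
\begin{equation*}
\Bohr(\Lambda_\eta,1/2) \subset E \quad\textrm{and}\quad |\Lambda_\eta| \geq \frac{3|G|}{4|E|}.
\end{equation*}
\end{lemma}
\begin{proof}
Put $\tau(\gamma):=\TV(B+\gamma,B+Y)$. The mutual information $\Delta(B;Y)$ is the average, over $\gamma$ drawn from the law of $Y$, of the Kullback-Leibler divergence of $B+\gamma$ from $B+Y$. So Pinsker's inequality gives $2\E\,\tau(Y)^2 \leq \eta^2/32$, and hence $\E\,\tau(Y) \leq \eta/8$. Choose $\gamma_0$ with $\tau(\gamma_0) \leq \eta/8$. Since $\TV(B,B+\gamma-\gamma_0) \leq \tau(\gamma)+\tau(\gamma_0)$, Markov's inequality yields
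\begin{equation*}
\P(Y-\gamma_0 \in \Lambda_\eta) \geq 3/4.
\end{equation*}
Together with (\ref{eqn.inv}) this gives the lower bound on $|\Lambda_\eta|$. If $x \in \Bohr(\Lambda_\eta,1/2)$ then
\begin{equation*}
\Re\big(\overline{\gamma_0(x)}\varphi_Y(x)\big) \geq \frac{3}{4}\cdot\frac{1}{2}-\frac{1}{4}>0,
\end{equation*}
so $\varphi_Y(x) \neq 0$ and $x \in E$.
\end{proof}

In the other direction, an upper bound for the entropy of $B$ stops these sets from being large.

\begin{lemma}\label{lem.size}
If $\max_\gamma\P(B=\gamma) \leq 1/N'$ and $\HH(B) \leq \log N'+h$ with $h>0$, then $|\Lambda_{1/2}| \leq 4e^{4h}N'$.
\end{lemma}
\begin{proof}
The function $v(\gamma):=-\log(N'\P(B=\gamma))$ is non-negative and $\E\, v(B) \leq h$. Thus the set $Q:=\{\gamma: v(\gamma) \leq 4h\}$ has $\P(B \in Q) \geq 3/4$ and $|Q| \leq e^{4h}N'$. Every $\gamma \in \Lambda_{1/2}$ has $\P(B+\gamma \in Q) \geq 1/4$, while the sum of these probabilities over all $\gamma \in \wh{G}$ is $|Q|$.
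\end{proof}

It follows that the iterated sumsets of $\Lambda_\eta$ grow slowly, and this makes its Bohr sets large. The argument is a dual form of the one in \cite[\S7]{San12}, where it is traced to Schoen and to Green and Ruzsa.

\begin{lemma}\label{lem.large}
Let $\Lambda \subset \wh{G}$ contain $0$, let $\delta \in (0,1]$, and let $t,n \in \N$ satisfy $n \geq 27t^2/\delta$ and $|n\Lambda| \leq e^t|\Lambda|$. Then
\begin{equation*}
|\Bohr(\Lambda,\delta)| \geq \frac{|G|}{2|n\Lambda|}.
\end{equation*}
\end{lemma}
\begin{proof}
Put $l_0:=\lceil 8t/\delta\rceil$ and $k:=t+2$, so that $l_0+1 \leq kl_0 \leq n$. As $(1+\delta/4)^{l_0} \geq e^t$, there is some $1 \leq l \leq l_0$ such that $Q:=l\Lambda$ has $|Q+\Lambda| \leq (1+\delta/4)|Q|$. Let $\varphi$ be the characteristic function of a uniform element of $Q$. For $\gamma \in \Lambda$ the sets $Q$ and $Q+\gamma$ both lie in $Q+\Lambda$, so their symmetric difference has size at most $\delta|Q|/2$, and
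\begin{equation*}
|1-\gamma(x)||\varphi(x)| \leq \delta/2 \textrm{ for all } x \in G.
\end{equation*}
Hence $\Bohr(\Lambda,\delta)$ contains every $x$ with $|\varphi(x)| \geq 1/2$.

The function $\varphi^k$ is the characteristic function of a variable supported on $kQ \subset n\Lambda$. By Parseval's theorem and Cauchy-Schwarz, $\sum_x|\varphi(x)|^{2k} \geq |G|/|n\Lambda|$. The points with $|\varphi(x)|<1/2$ contribute at most
\begin{equation*}
4^{1-k}\sum_x|\varphi(x)|^2=\frac{|G|}{4^{t+1}|Q|} \leq \frac{|G|}{2e^t|\Lambda|} \leq \frac{|G|}{2|n\Lambda|}
\end{equation*}
to this sum, and each remaining point contributes at most $1$.
\end{proof}

To pass from a Bohr set to a coset progression we quote the following consequence of the geometry of numbers.

\begin{lemma}[{\cite[Proposition 9.2]{San12}}]\label{lem.prog}
Let $\Lambda \subset \wh{G}$, $d \in \N$ and $0<\delta<1/(4(3d+1))$. If $|\Bohr(\Lambda,(3d+1)\delta)|<2^d|\Bohr(\Lambda,\delta)|$, then $\Bohr(\Lambda,\delta)$ contains a proper coset progression of dimension at most $d$ and size at least $\exp(-O(d\log 2d))|\Bohr(\Lambda,\delta)|$.
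\end{lemma}

\section{Proof of the main theorem}\label{sec.pf}

We first assemble the results of the last two sections.

\begin{proof}[Proof of Theorem \ref{thm.many}]
Put
\begin{equation*}
\ell:=\lceil\log_2\log 16L\rceil+C_1 \quad\textrm{and}\quad m:=2^{5\ell^2},
\end{equation*}
where $C_1 \in \N$ is an absolute constant to be chosen. Then $m \leq \omega(L)^{O(1)}$.

We may assume that $G$ is finite. Indeed, the group generated by $A$ is the product of a finite group and some $\Z^a$. Reducing the coordinates of $\Z^a$ modulo a large enough integer gives a homomorphism to a finite group which is a Fre{\u\i}man $2$-isomorphism on $mA-mA$. Its inverse fixes $0$, and so carries proper symmetric coset progressions to proper symmetric coset progressions of the same size and dimension \cite[Proposition 5.24]{TV}.

Let $N$, $B$ and $Y$ be as in Proposition \ref{prop.iter}. Lemma \ref{lem.size}, with $N'=N/K^4$, gives
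\begin{equation}\label{eqn.half}
|\Lambda_{1/2}| \leq \exp(O(4^\ell L))N.
\end{equation}
Since $4^\ell \leq m$ and $|mA-mA| \leq K^{2m}|A|$, there is a natural number $t=O(mL)$ with
\begin{equation}\label{eqn.t}
|\Lambda_{1/2}| \leq e^{t/2}N \quad\textrm{and}\quad |mA-mA| \leq \tfrac{3}{4}e^{t/2}|A|.
\end{equation}
The implied constants here do not depend on $C_1$. Set
\begin{equation*}
d:=3t,\quad \delta:=\frac{1}{5(3d+1)},\quad n:=1350t^3,\quad \eta:=\frac{1}{2n},
\end{equation*}
and note that $n \geq 27t^2/\delta$. We have
\begin{equation*}
\eta^{-2}\Delta(B;Y)=O(2^{30\ell^2+\ell-2^\ell}L^7),
\end{equation*}
and we choose $C_1$ large enough that this is at most $1/32$.

Write $\Lambda:=\Lambda_\eta$. By Lemma \ref{lem.conc} and (\ref{eqn.t}),
\begin{equation}\label{eqn.inside}
\Bohr(\Lambda,1/2) \subset mA-mA \quad\textrm{and}\quad |\Lambda| \geq e^{-t/2}N.
\end{equation}
As $n\Lambda \subset \Lambda_{1/2}$ we have $|n\Lambda| \leq e^{t/2}N \leq e^t|\Lambda|$. Lemma \ref{lem.large} therefore applies, and
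\begin{equation*}
|\Bohr(\Lambda,\delta)| \geq \tfrac{1}{2}e^{-t/2}|A|.
\end{equation*}
On the other hand $(3d+1)\delta=1/5$, so (\ref{eqn.t}) and (\ref{eqn.inside}) give
\begin{equation*}
|\Bohr(\Lambda,(3d+1)\delta)| \leq e^{t/2}|A| \leq 2e^t|\Bohr(\Lambda,\delta)|<2^d|\Bohr(\Lambda,\delta)|.
\end{equation*}
By Lemma \ref{lem.prog} there is a proper coset progression $M_0 \subset \Bohr(\Lambda,\delta)$ of dimension at most $3t$ and size at least $\exp(-O(t\log 2t))|A|$.

Discard an endpoint from each side of $M_0$ which has an even number of terms, and translate the centre of what is left to $0$. This gives a proper symmetric coset progression
\begin{equation*}
M \subset M_0-M_0 \subset \Bohr(\Lambda,2\delta) \subset mA-mA
\end{equation*}
with $|M| \geq 2^{-d}|M_0|$. Since $t\log 2t \leq L\omega(L)^{O(1)}$, the first assertion is proved.

Now suppose that $G$ is finite and $N \leq K$. Put $s:=1+\log_2|\Lambda_{1/2}|$. Then $s=O(L\log^216L)$ by (\ref{eqn.half}), and $s \leq n$ provided we took $t \geq L$, as we may. Let $\Sigma$ be a maximal subset of $\Lambda$ whose subset sums are all distinct. Any $\lfloor s\rfloor$ elements of $\Sigma$ would have more than $|\Lambda_{1/2}|$ subset sums, all lying in $n\Lambda \subset \Lambda_{1/2}$. Hence $|\Sigma|<s$. By maximality every element of $\Lambda$ is a combination of elements of $\Sigma$ with coefficients in $\{-1,0,1\}$. It follows that
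\begin{equation*}
\Bohr(\Sigma,1/(2s)) \subset \Bohr(\Lambda,1/2) \subset mA-mA,
\end{equation*}
which is the second assertion.
\end{proof}

To come down to four summands we use the lemma of Croot and Sisask \cite{CS} in the following form.

\begin{lemma}[{\cite[Lemma 4.3]{San12}}]\label{lem.cs}
Let $S$ be a finite non-empty subset of an Abelian group $G$ with $|S+S| \leq K|S|$, and let $p \geq 2$, $\epsilon \in (0,1]$ and $f \in \ell^p(G)$. Then some translate of $S$ contains a set $X$ with $|X| \geq (2K)^{-O(\epsilon^{-2}p)}|S|$ such that
\begin{equation}\label{eqn.ap}
\|\rho_x(f \ast \mu_S)-f \ast \mu_S\|_{\ell^p(G)} \leq \epsilon\|f\|_{\ell^p(G)}
\end{equation}
for all $x \in X$.
\end{lemma}

Theorem \ref{thm.many} lets us make this set of almost periods structured at almost no cost.

\begin{theorem}\label{thm.ap}
Under the hypotheses of Lemma \ref{lem.cs}, put $R:=\epsilon^{-2}p\log 2K$. Then (\ref{eqn.ap}) holds for all $x$ in a proper symmetric coset progression $M$ with
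\begin{equation*}
\dim M \leq R\omega(R)^{O(1)} \quad\textrm{and}\quad |M| \geq \exp(-R\omega(R)^{O(1)})|S|.
\end{equation*}
If $G$ is finite and $S$ has density at least $1/K$, then it also holds on a Bohr set whose rank and reciprocal radius are at most $R\omega(R)^{O(1)}$.
\end{theorem}
\begin{proof}
We use $R$ only as an upper bound, so we may assume that it exceeds any fixed absolute constant. Let $C_2$ be such that $m \leq \omega(L)^{C_2}$ in Theorem \ref{thm.many}, and put $k:=\lceil\omega(R)^{4C_2}\rceil$.

Apply Lemma \ref{lem.cs} with $\epsilon/2k$ in place of $\epsilon$ to get a set $X$. Translation is an isometry of $\ell^p(G)$, so by the triangle inequality (\ref{eqn.ap}) holds for every $x \in kX-kX$. We also have
\begin{equation*}
|X+X| \leq K|S| \leq K'|X|, \quad\textrm{where}\quad L':=\log 2K'=O(k^2R).
\end{equation*}
If $S$ has density at least $1/K$, then $X$ has density at least $1/K'$.

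Since $R$ is large, $\log 16L' \leq (\log 16R)^2$, and so $\omega(L') \leq \omega(R)^4$. Thus when we apply Theorem \ref{thm.many} to $X$ we get $m \leq k$, and the progression and the Bohr set it provides lie in $kX-kX$. The stated bounds follow because $L' \leq R\omega(R)^{O(1)}$ and $|X| \geq e^{-L'}|S|$.
\end{proof}

The main theorem now follows as in \cite{San12}, from H\"older's inequality and an identity of L\'opez and Ross.

\begin{proof}[Proof of Theorem \ref{thm.main}]
We have $|S+S| \leq K^2|A| \leq K^3|S|$. Apply Theorem \ref{thm.ap} to the set $-S$ with
\begin{equation*}
f:=1_{A+S},\quad p:=2+\log K \quad\textrm{and}\quad \epsilon:=1/4,
\end{equation*}
so that $R=O(L^2)$. The function $f \ast \mu_{-S}$ is identically $1$ on $A$. So if $x$ is one of the resulting almost periods, then H\"older's inequality gives
\begin{equation*}
\frac{1}{|A|}\sum_{a \in A}|f \ast \mu_{-S}(a+x)-1| \leq \epsilon\Big(\frac{|A+S|}{|A|}\Big)^{1/p} \leq \frac{e}{4}<1.
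\end{equation*}
In particular $a+x+s \in A+S$ for some $a \in A$ and $s \in S$, and so $x \in (A-A)+(S-S)$. Since $|S| \geq |A+S|/K$, both assertions follow.
\end{proof}

\section{Concluding remarks and applications}\label{sec.end}

\subsection*{The polynomial Bogolyubov conjecture}
In $\F_2^n$ the conjecture says that for some absolute $m$ the set $mA$ always contains a subspace of size $(2K)^{-O(1)}|A|$. Theorem \ref{thm.exp} approaches this from two sides. It gives the conjectured size with $O((\log L)^{\log_23})$ summands, and it gives the exponent $1+\epsilon$ with $O(\epsilon^{-\log_23})$ summands. We have not been able to obtain the exponent $1+o(1)$ with a fixed number of summands. In general groups we fall further short, since we have no exponent below $2$ with a bounded number of summands. A substitute for Lemma \ref{lem.step} which used only boundedly many copies of $Y$ would remedy this.

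\subsection*{Almost-periodicity}
Theorem \ref{thm.ap} is sharp up to the factor $\omega(R)^{O(1)}$. By \cite[Theorem 4]{HKL} there are sets $A \subset \F_2^n$ of arbitrarily small density $\alpha$, and functions $f:\F_2^n \rightarrow \{0,1\}$, with the following property. The mean of $f$ is at least $0.9$ with respect to $\mu_A \ast \mu_A$, but at most $0.1$ with respect to $\mu_A \ast \mu_A \ast \mu_V$ for every subspace $V$ of codimension at most $c\log^2\alpha^{-1}$, where $c>0$ is absolute. By H\"older's inequality, no such $V$ can consist of almost periods in the sense of (\ref{eqn.ap}) with $S=A$, $p=2+\log\alpha^{-1}$ and $\epsilon=1/4$. For these parameters $R$ is of order $\log^2\alpha^{-1}$. So any argument which lowers the exponent $2$ in Theorem \ref{thm.main} must do more than find almost periods of $f \ast \mu_A$ for an arbitrary bounded $f$.

\subsection*{Fre{\u\i}man's theorem}
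In Theorem \ref{thm.many} we have $|A+M| \leq K^{2m+1}|A|$. Ruzsa's covering lemma then shows that $A$ is covered by $\exp(L^{1+o(1)})$ translates of $M-M$, which is a coset progression of dimension $L^{1+o(1)}$ and size at most $\exp(L^{1+o(1)})|A|$. A covering theorem of this strength, with a better $o(1)$ term and with convex progressions, is due to Raghavan \cite{Rag}; it improves the exponent $3+o(1)$ of Konyagin and Sanders \cite{San13}. Our proof is a different one, and it also places the progression in a short sumset of $A$, which the method of \cite{Rag} does not.

\subsection*{Long arithmetic progressions in sumsets}
A proper progression $M$ in $\Z$ has a side of length at least $|M|^{1/\dim M}$. So Theorem \ref{thm.main} shows that if $A \subset \{1,\dots,N\}$ has density $\alpha$, then $2A-2A$ contains an arithmetic progression of length $\Omega(N^{1/d})$ for some $d \leq \log^{2+o(1)}(2/\alpha)$.

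\appendix

\section{Proof of Theorem \ref{thm.exp}}

In a group of exponent $r$ there is a perfect packing on $r+1$ indices, and the argument becomes much shorter. We treat dense sets first.

\begin{proposition}\label{prop.dense}
Let $G$ be a finite Abelian group of exponent dividing $r\geq 2$, let $A \subset G$ have density at least $1/K$, and let $\ell \in \N$ and $m:=2(r+1)^\ell$. Then $mA-mA$ contains a subgroup of index at most $\exp(O(r^2\log r\cdot L^{1+1/(2^\ell-1)}))$.
\end{proposition}
\begin{proof}
We begin with the analogue of Lemma \ref{lem.step}. Given $B$, $Y$ and $\kappa \geq 1$, we claim that there is a variable $B^*$ and an $(r+1)$-fold sifting $Y^*$ of $Y$ with
\begin{equation}\label{eqn.expstep}
\HH(B^*) \leq \HH(B)+r(r+1)\kappa\Delta(B;Y) \quad\textrm{and}\quad \Delta(B^*;Y^*) \leq \Delta(B;Y)/\kappa.
\end{equation}
Let $B_t$ be the sum of $B$ and $rt$ independent copies of $Y$, and put $k:=\lceil(r+1)\kappa\rceil$. There is some $0 \leq t<k$ with
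\begin{equation*}
\Delta(B_t;Y)-\Delta(B_{t+1};Y) \leq \Delta(B;Y)/k,
\end{equation*}
and $B^*:=B_t$ satisfies the first inequality in (\ref{eqn.expstep}). Apply Proposition \ref{prop.key} to $B^*$ with $j=r+1$, all $c_i=1$, and weight $1/r$ on each set of size $r$. All the loads are $1$ and $(r+1)\cdot Y^{(u)}=Y^{(u)}$. Hence some sifting $Y^*$ has $\Delta(B^*;Y^*) \leq (r+1)\Delta(B;Y)/k$, and the claim is proved.

Start from $B_0:=0$ and $Y_0:=Z$, with $Z$ as in Proposition \ref{prop.start}, so that $\Delta(B_0;Y_0)=\HH(Z) \leq 15L$. Put
\begin{equation*}
T:=(1920L)^{1/(2^\ell-1)},
\end{equation*}
and for $\nu=0,\dots,\ell-1$ obtain $(B_{\nu+1},Y_{\nu+1})$ from $(B_\nu,Y_\nu)$ by (\ref{eqn.expstep}) with $\kappa=2T^{2^\nu}$. By induction
\begin{equation*}
\Delta(B_\nu;Y_\nu) \leq 15L\cdot 2^{-\nu}T^{1-2^\nu} \quad\textrm{and}\quad \HH(B_{\nu+1})-\HH(B_\nu) \leq 30r(r+1)2^{-\nu}TL.
\end{equation*}
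Thus $B:=B_\ell$ and $Y:=Y_\ell$ have $\HH(B)=O(r^2TL)$ and $\Delta(B;Y) \leq 1/128$, and $Y$ is band-limited to $mA-mA$ by Lemma \ref{lem.sift}. By Lemma \ref{lem.conc}, $mA-mA$ contains the annihilator of the group $W$ generated by $\Lambda_{1/2}$. That annihilator has index $|W|$, so it remains to bound $|W|$.

Choose $\gamma_1,\dots,\gamma_d \in \Lambda_{1/2}$ generating $W$, in such a way that the groups $W_i:=\langle\gamma_1,\dots,\gamma_i\rangle$, with $W_0=\{0\}$, strictly increase. Let $B^{[i]}$ be the image of $B$ in $\wh{G}/W_i$. From each coset of $W_i/W_{i-1}$ pick a most likely value of $B^{[i-1]}$. Call the resulting set $P$, and put $q:=\P(B^{[i-1]} \in P)$. As $P$ and $P-\gamma_i$ are disjoint,
\begin{equation*}
q-(1-q) \leq \TV(B,B+\gamma_i) \leq 1/2,
\end{equation*}
and so $q \leq 3/4$. Entropy is at least minus the logarithm of the largest atom, so by Jensen's inequality
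\begin{equation*}
\HH(B^{[i-1]}\mid B^{[i]}) \geq \log(1/q) \geq \log(4/3).
\end{equation*}
Summing over $i$ gives $d\log(4/3) \leq \HH(B)$. Since $|W| \leq r^d$ and $T=O(L^{1/(2^\ell-1)})$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.exp}]
The main theorem of \cite{GGMT2} states that if $G$ has exponent $r$ and $|A+A| \leq K|A|$, then $A$ is covered by at most $(2K)^{O(r^3)}$ cosets of a subgroup $H$ with $|H| \leq |A|$. It follows that $|H| \geq (2K)^{-O_r(1)}|A|$, and that some translate of $A$ meets $H$ in a set of density at least $(2K)^{-O_r(1)}$ in $H$. Applying Proposition \ref{prop.dense} to this set gives the first assertion of (1). For the second, take the least $\ell$ with $2^\ell \geq 1+\log 16L$.

For (2) keep this $\ell$, and put $k:=2(r+1)^\ell=O_r((\log 16L)^{\log_2(r+1)})$. Apply Lemma \ref{lem.cs} to $-S$, with $f$ and $p$ as in the proof of Theorem \ref{thm.main} and with $\epsilon=1/8k$. As in \S\ref{sec.pf}, we get a set $X$ with $kX-kX \subset (A-A)+(S-S)$, such that $|X| \geq e^{-L'}|S|$ and $|X+X| \leq \frac{1}{2}e^{L'}|X|$ for some $L'=O(k^2L^2)$. Since $\log L'=O_r(\log 16L)$, we have $(L')^{1/(2^\ell-1)}=O_r(1)$. Part (1), applied to $X$, now provides a subgroup of $kX-kX$ of size at least $\exp(-O_r(k^2L^2))|A+S|$.
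\end{proof}

\end{document}
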